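\documentclass[english]{article}

\title{Hilbert's Tenth Problem for function fields over fields with an extension of degree divisible by 2 or 3}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{babel}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{paralist}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lau}[1]{(\!(#1)\!)}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\red}{red}

\newtheorem{st}{Theorem}[section]
\newtheorem{prop}[st]{Proposition}
\newtheorem{lem}[st]{Lemma}
\newtheorem{gev}[st]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[st]{Definition}

\begin{document}

\maketitle

\begin{abstract}
Let $K$ be a field of characteristic zero such that $K(\sqrt{-1})$ has a finite extension
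of degree divisible by $2$ or $3$, and let $F$ be a function field in one variable over $K$.
We prove a norm identity for multiplication by a prime on an elliptic curve with complex multiplication.
Together with the three primes theorem, it yields a diophantine model of $\Z$ in $F$,
so Hilbert's Tenth Problem for $F$ has a negative answer.
The field $K$ need not be real, p-adic or large.
The proof also works in characteristic at least $5$ if $K$ is not algebraic over a finite field.
\end{abstract}

\section{Introduction}

In \cite{degroote-demeyer}, Degroote and Demeyer showed that diophantine equations over $K(t)$
are undecidable for every p-adic field $K$.
Kim and Roush \cite{kim-roush-padic} had done this for odd residue characteristic.
Both proofs depend on the arithmetic of quadratic forms over $K$.
We give a proof which needs only a weak condition on the degrees of the finite extensions of $K$,
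and which applies to all function fields over $K$.

For a field $F$ and a finitely generated subfield $F_0$,
Hilbert's Tenth Problem for $F$ with coefficients in $F_0$
asks for an algorithm that decides whether a finite system of polynomial equations over $F_0$
has a solution in $F$.
The original problem over $\Z$ has a negative answer by the work of
Davis, Putnam, Robinson and Matiyasevich \cite{matiyasevich}.
For function fields over a base field $K$, negative answers are known in the following cases.
Denef \cite{denef-real} treated $K(t)$ with $K$ formally real.
Moret-Bailly \cite{moret-bailly} treated real function fields,
and he and Eisentr\"ager \cite{eisentraeger-padic} treated function fields over subfields of p-adic fields with $p$ odd.
Function fields of dimension at least $2$ over $\C$ are dealt with in \cite{kim-roush-complex,eisentraeger-complex},
and a class of valued base fields in \cite{demeyer-valued}.
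In positive characteristic, Eisentr\"ager and Shlapentokh \cite{eisentraeger-shlapentokh}
settled all $K$ without an algebraically closed subfield.

The most general recent results concern large fields.
A field is \emph{large} if every smooth curve over it with a rational point has infinitely many.
Becher, Daans and Dittmann \cite{bdd} covered function fields in one variable over global fields,
and over large fields $K$ for which $K(\sqrt{-1})$ has a separable extension of even degree.
Daans improved the second case as follows.

\begin{st}[{\cite[Theorem II]{daans}}]\label{daans}
Let $K_1 \subseteq K$ be fields with $K_1$ large.
Let $F$ be a function field in one variable over $K$ and $F_0$ a finitely generated subfield with $F = KF_0$.
If $K(\sqrt{-1})$ does not contain the algebraic closure of $F_0 \cap K_1$,
then Hilbert's Tenth Problem for $F$ with coefficients in $F_0$ has a negative answer.
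\end{st}

In the introduction of \cite{daans}, Daans asks whether largeness can be dropped, at least for $F = K(t)$.
We show that it can, under a condition at the primes $2$ and $3$.

\begin{st}\label{main}
Let $K$ be a field of characteristic different from $2$ and $3$, not algebraic over a finite field.
Assume that $K(\sqrt{-1})$ has a finite separable extension of degree divisible by $2$ or $3$.
Let $F$ be a function field in one variable over $K$.
Then $\Z$ has a diophantine model in $F$, and Hilbert's Tenth Problem for $F$
with coefficients in a suitable finitely generated subfield has a negative answer.
\end{st}

The field of coefficients can be prescribed.

\begin{st}\label{main-coeff}
Let $K$ be a field of characteristic different from $2$ and $3$,
and let $F$ be a function field in one variable over $K$.
Let $K_0$ be an infinite finitely generated subfield of $K$, and let $F_0 \subseteq F$
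be a function field in one variable over $K_0$ with $F = KF_0$.
Assume that the relative algebraic closure $\widetilde K_0$ of $K_0$ in $K(\sqrt{-1})$
has a finite separable extension of degree divisible by $2$ or $3$.
Then $\Z$ has a diophantine model in $F$, and Hilbert's Tenth Problem for $F$
with coefficients in $F_0$ has a negative answer.
\end{st}

\begin{gev}\label{examples}
Hilbert's Tenth Problem has a negative answer for the following fields,
with coefficients in a suitable finitely generated subfield:
\begin{compactenum}[(a)]
\item function fields in one variable over any subfield $K$ of any p-adic field;
\item function fields in one variable over any Galois extension $K \neq \overline{\Q}$ of $\Q$;
\item function fields in one variable over any Hilbertian field of characteristic different from $2$ and $3$;
\item finitely generated extensions of transcendence degree at least $2$
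of any field of characteristic different from $2$ and $3$.
\end{compactenum}
For $F = K(t)$ in cases (a) and (b), coefficients in $\Z[t]$ suffice.
\end{gev}

Case (a) contains the undecidability theorem of \cite{degroote-demeyer}.
Case (b) includes the maximal abelian and the maximal solvable extension of $\Q$.
It also includes $K = \Q(\mu_{2^\infty})$, which is not real, embeds in no p-adic field and has no large subfield.
(Elliptic curves over $\Q$ have finite rank over this field by \cite{kato},
whereas they have infinite rank over large fields of characteristic zero by \cite{fehm-petersen}.)

We do not reach every base field.
In characteristic zero, Theorems~\ref{daans} and~\ref{main} leave out
algebraically closed fields, real closed fields, and non-large fields $K$ for which
all finite extensions of $K(\sqrt{-1})$ have degree prime to $6$.
The primes $2$ and $3$ appear because they are the possible prime orders of an automorphism of an elliptic curve.
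Also, \cite{degroote-demeyer,bdd,daans} prove undecidability by giving an existential definition of a valuation ring.
We give no such definition, and we construct the model of $\Z$ directly.

As in \cite{denef-real}, integers are represented by the multiples of a point on an elliptic curve.
Multiplication is reduced to the statement that one pair of points is a multiple of another.
This reduction, and the idea of testing the statement by a norm equation, go back to
Kim and Roush \cite{kim-roush-complex}; see also \cite{eisentraeger-complex,demeyer-valued}.
They solve the norm equation by Tsen's theorem.
We solve it by an explicit identity, which is available when the multiplier is a prime in a fixed residue class.
The identity is related to the known fact that suitable isogenies of elliptic curves
induce bijections on rational points \cite{fried,gms}.
We pass from primes to all integers with the three primes theorem.
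Additive results on primes have been used for Hilbert's Tenth Problem before, for a different purpose,
in \cite{koymans-pagano}.

Section~\ref{sec-definitions} fixes the terminology and recalls the results we use.
In Section~\ref{sec-identity} we prove the norm identity.
It holds only after adjoining square or cube roots of three constants which depend on the prime.
We know no existential definition of the constants, so we must allow roots of arbitrary elements of $F$.
The main work is in Section~\ref{sec-norm}, where we arrange that such roots do no harm:
we pass to a finite extension of $F$ with a place at which every element of $F$ is a square, respectively a cube,
and we put all the points to be tested above that one place.
Section~\ref{sec-undec} contains the diophantine model and the proofs of the results above.

\section{Definitions}\label{sec-definitions}

All fields in this paper have characteristic different from $2$ and $3$.

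\begin{defi}
Let $\Lambda$ be a field.
A subset of $\Lambda^n$ is \emph{diophantine} if it is a projection of the solution set
of a finite system of polynomial equations over $\Lambda$.
A \emph{diophantine model} of a ring $R$ in $\Lambda$ is an injection $R \to \Lambda^n$
under which $R$ and the graphs of addition and multiplication have diophantine images.
\end{defi}

Finite unions, finite intersections and projections of diophantine sets are diophantine,
and so is the condition $x \neq 0$.
We often use \emph{restriction of scalars}.
If $A$ is a commutative $\Lambda$-algebra with a given finite basis,
then a system of equations over $A$ can be rewritten as a system over $\Lambda$ in the coordinates of the unknowns.
The new equations are polynomial in the structure constants of $A$,
so these constants may themselves depend on unknowns.
In particular, a diophantine model in a finite extension of $\Lambda$ gives one in $\Lambda$.

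Let $\Ok = \Z[\omega]$, where $\omega^2 + \omega + 1 = 0$.

\begin{st}[\cite{denef-quadratic}]\label{denef}
The subset $\Z$ is diophantine in the ring $\Ok$.
\end{st}

Next we recall Vinogradov's theorem for primes in arithmetic progressions.

\begin{st}[\cite{ayoub}]\label{threeprimes}
Let $m \geq 1$ and let $b$ be prime to $m$.
Every sufficiently large odd integer $n \equiv 3b \pmod m$ is a sum of three primes congruent to $b$ modulo $m$.
\end{st}

\begin{defi}
Fix the characteristic of the fields under consideration.
A prime $q$ is \emph{good} if $q \equiv 7 \pmod{36}$ and $q$ is not the characteristic.
We put $m = 36$ in characteristic zero and $m = 36p$ in characteristic $p$.
\end{defi}

\begin{gev}\label{sixprimes}
Every multiple of $m$ equals $q_1 + q_2 + q_3 - q_4 - q_5 - q_6$ for some good primes $q_1, \dots, q_6$.
\end{gev}

\begin{proof}
Choose $b \equiv 7 \pmod{36}$ prime to $m$.
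All primes congruent to $b$ modulo $m$ are good, and all integers congruent to $3b$ modulo $m$ are odd.
A multiple of $m$ is the difference of two arbitrarily large integers of the latter kind.
\end{proof}

We use standard facts on elliptic curves from \cite{silverman}.
Consider a field with a chosen primitive cube root of unity, also denoted by $\omega$.
For $b \neq 0$ in this field, let $E_b$ be the elliptic curve
\[
	y^2 = x^3 + b,
\]
with neutral element $0$.
The group $\mu_6$ acts on $E_b$ by $[\zeta](x,y) = (\zeta^{-2} x, \zeta^{-3} y)$.
This embeds $\Ok$ in the ring $\End(E_b)$ of endomorphisms over the algebraic closure.
The function
\[
	z = x/y
\]
is a uniformizer at $0$ and satisfies $z \circ [\zeta] = \zeta z$.
The support $\Sigma$ of $\dv z$ consists of $0$, the two points with $x = 0$ and the three points with $y = 0$.
These have order $1$, $3$ and $2$ respectively, so $\Sigma \subseteq E_b[6]$.

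\begin{lem}\label{basic}
\begin{compactenum}[(i)]
\item\label{faithful} If $P$ has infinite order, then $\psi \mapsto \psi P$ is injective on $\End(E_b)$.
\item\label{centralizer} The centralizer of $\omega$ in $\End(E_b)$ is $\Ok$.
\item\label{torsion} If $E_b$ is defined over a finitely generated field,
then only finitely many torsion points have degree at most $3$ over that field.
\end{compactenum}
\end{lem}

\begin{proof}
A non-zero endomorphism has finite kernel, which gives (\ref{faithful}).
The algebra $\End(E_b) \otimes \Q$ is a quadratic field or a quaternion algebra,
so $\Q(\omega)$ is its own centralizer.
Endomorphisms are integral over $\Z$, and (\ref{centralizer}) follows.

For (\ref{torsion}), we may enlarge the field and assume $b = 1$.
Torsion points are then algebraic over the prime field.
The algebraic closure of the prime field in a finitely generated field is a finite extension,
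so the points in question have bounded degree over the prime field.
In positive characteristic this proves finiteness.
In characteristic zero the points also have bounded height, and Northcott's theorem applies.
\end{proof}

\section{A norm identity for multiplication by a prime}\label{sec-identity}

In this section, $\ell$ is $2$ or $3$ and $q$ is a good prime.
Let $\kappa$ be the field generated by $\omega$ over the prime field.
It is perfect and contains $\mu_\ell$.

\begin{prop}\label{identity}
There exist $d_1, d_2, d_3 \in \kappa^*$ and a non-zero function $w$ on $E_1$,
defined over $\kappa' = \kappa(d_1^{1/\ell}, d_2^{1/\ell}, d_3^{1/\ell})$,
such that all zeros and poles of $w$ are torsion points and
\begin{equation}\label{eq-identity}
	\frac{z \circ [q]}{z} = \prod_{\zeta \in \mu_\ell} w \circ [\zeta].
\end{equation}
\end{prop}

\begin{proof}
Since $q \equiv 7 \pmod{36}$, the prime $\ell$ divides $q-1$ exactly once.
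Hence $\F_q^*$ is the direct product of the group $U$ of $\ell$-th powers and the subgroup of order $\ell$.

The polynomial $T^2 + T + 1$ has two distinct roots in $\F_q$.
It annihilates $[\omega]$ on $E_1[q]$, and $[\omega]$ has determinant $1$ there by the Weil pairing.
So both roots occur as eigenvalues.
Let $e_1, e_2$ be a basis of eigenvectors.
The absolute Galois group of $\kappa$ commutes with $[\omega]$,
so it acts on $\F_q e_i$ through a character $\rho_i$ with values in $\F_q^*$.
By Kummer theory, the kernel of $\rho_i$ modulo $U$ has fixed field $\kappa(d_i^{1/\ell})$ for some $d_i \in \kappa^*$.
This defines $d_1$ and $d_2$, and we put $d_3 = q$.

Consider the set
\[
	S = \{ u_1 e_1 + u_2 e_2 \mid u_1 \in U,\ u_2 \in \F_q \} \cup \{ u_2 e_2 \mid u_2 \in U \}.
\]
It is stable under the absolute Galois group of $\kappa'$, on which $\rho_1$ and $\rho_2$ take values in $U$.
A generator of $\mu_\ell$ multiplies each $e_i$ by an element of order $\ell$.
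Therefore the sets $[\zeta] S$ with $\zeta \in \mu_\ell$ form a partition of $E_1[q] \setminus \{0\}$.

Write $\dv z = \sum_{Q \in \Sigma} n_Q (Q)$ and define
\[
	\Delta = \sum_{Q \in \Sigma} \sum_{T \in S} n_Q \, (Q + T).
\]
We have $\sum n_Q = 0$ in $\Z$ and $\sum n_Q Q = 0$ in $E_1$.
So $\Delta$ has degree zero and sum zero, and is principal.
It is defined over $\kappa'$, hence $\Delta = \dv w$ with $w \in \kappa'(E_1)$.
The point $0$ is not in the support of $\Delta$, because $E_1[6] \cap E_1[q] = \{0\}$.
We scale $w$ so that $w(0)^\ell = q$.

Since $q \equiv 1 \pmod 6$, the \'etale map $[q]$ fixes every point of $\Sigma$.
The divisor of $z$ is invariant under $\mu_\ell$.
It follows that
\[
	\dv \frac{z \circ [q]}{z}
	= \sum_{Q \in \Sigma} \ \sum_{T \in E_1[q] \setminus \{0\}} n_Q \, (Q + T)
	= \sum_{\zeta \in \mu_\ell} [\zeta]^* \Delta.
\]
So the two sides of \eqref{eq-identity} have the same divisor.
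They both take the value $q$ at $0$, since $[q]$ acts on the tangent space as multiplication by $q$.
\end{proof}

On a twist of $E_1$, the product in \eqref{eq-identity} becomes a norm.
Let $\alpha \neq 0$, let $E = E_{\alpha^{6/\ell}}$ and choose $\beta$ with $\beta^\ell = \alpha$.
Then
\begin{equation}\label{eq-iota}
	\iota \colon E \to E_1, \qquad (x,y) \mapsto (\beta^{-2} x, \beta^{-3} y)
\end{equation}
is an isomorphism with $z \circ \iota = \beta z$.
A field automorphism which sends $\beta$ to $\zeta\beta$, with $\zeta \in \mu_\ell$,
changes $\iota$ into $[\zeta] \circ \iota$.

\begin{gev}\label{twisted}
Let $d_1, d_2, d_3$ be as in Proposition~\ref{identity}.
Let $L$ be an extension field of $\kappa$ containing $\alpha$ and $\ell$-th roots of $d_1, d_2, d_3$.
If $R \in E(L)$ has infinite order, then $z(qR)/z(R)$ is a norm from $L[W]/(W^\ell - \alpha)$ to $L$.
\end{gev}

\begin{proof}
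If $\alpha$ is an $\ell$-th power in $L$, then the algebra is split and every element is a norm.
Otherwise it is the cyclic extension $L(\beta)$ of degree $\ell$.
We may view $\kappa'$ as a subfield of $L$.
The point $\iota R$ has infinite order, so $w(\iota R) \in L(\beta)^*$.
The conjugates of $\iota R$ over $L$ are the points $[\zeta] \iota R$.
By \eqref{eq-identity}, the norm of $w(\iota R)$ is
\[
	\prod_{\zeta \in \mu_\ell} w([\zeta] \iota R) = \frac{z(q \iota R)}{z(\iota R)} = \frac{z(qR)}{z(R)}. \qedhere
\]
\end{proof}

\section{Solvability of a certain class of norm equations}\label{sec-norm}

From now on, $K$, $F$, $K_0$, $F_0$ and $\widetilde K_0$ are as in Theorem~\ref{main-coeff}.
Fix $\ell \in \{2,3\}$ dividing the degree of some finite separable extension of $\widetilde K_0$.
Let $\overline{K}_0 \subseteq \overline{K}$ be the algebraic closures of $K_0$ and $K$ inside an algebraic closure of $F$.
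We first choose the auxiliary objects.

\begin{prop}\label{setup}
There exist a finite extension $k_0$ of $K_0$ containing $\mu_{12}$
and a field $M$ with $k_0 K \subseteq M \subseteq \overline{K}$, such that the following hold.
\begin{compactenum}[(i)]
\item\label{s-curves} There are smooth projective geometrically integral curves $B$ and $C$ over $k_0$
with $k_0(B) = k_0 F_0$ and $k_0(C) = k_0(B)(s)$,
where $s^\ell$ is a uniformizer of $B$ at a $k_0$-rational point.
We write $o$ for the unique point of $C$ above that point.
\item\label{s-t} There is a function $t \in k_0(C)$ with divisor of zeros $\delta \cdot (o)$,
where $\delta \geq 1$ is divisible neither by $\ell$ nor by the characteristic.
\item\label{s-hom} Every morphism $C \to E_1$ over $\overline{K}$ which sends $o$ to $0$ is defined over $k_0$.
\item\label{s-a} The group $M^*/M^{*\ell}$ has order $\ell$ and is generated by an element $a \in k_0^*$.
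\item\label{s-P} For $\alpha$ with $\alpha^\ell = a$, the curve $E = E_{\alpha^{6/\ell}}$
has a point $P \in E(k_0(\alpha))$ of infinite order.
\end{compactenum}
\end{prop}

\begin{proof}
Choose $B$, $s$, $C$ and $t$ over $\overline{K}_0$.
By Riemann--Roch, $t$ exists for every sufficiently large $\delta$.
The morphisms in (\ref{s-hom}) correspond to homomorphisms from the Jacobian of $C$ to $E_1$.
These are defined over $\overline{K}_0$ and form a finitely generated group.
So (\ref{s-curves})--(\ref{s-hom}) hold for some finite extension $k_0$ of $K_0$ containing $\mu_{12}$,
and they remain true when $k_0$ is enlarged.

Let $N$ be a finite Galois extension of $\widetilde K_0$ of degree divisible by $\ell$.
It is linearly disjoint from $K(\sqrt{-1})$ over $\widetilde K_0$.
Hence some automorphism $\tau$ of $\overline{K}$ over $K(\sqrt{-1})$ has order $\ell$ on $N$.
Replacing $\tau$ by its $\ell$-component, we may assume that it topologically generates a pro-$\ell$ group.
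The restriction of $\tau$ to $\overline{K}_0$ is non-trivial and fixes $\sqrt{-1}$,
so it has infinite order by the Artin--Schreier theorem.
We replace $\tau$ by a power $\tau^{\ell^r}$ which fixes $k_0$.
Let $M$ be the fixed field of $\tau$ and put $M_0 = M \cap \overline{K}_0$.
The absolute Galois groups of $M$ and $M_0$ are both isomorphic to $\Z_\ell$, and restriction identifies them.
By Kummer theory, $M^*/M^{*\ell}$ has order $\ell$ and is generated by some $a \in M_0^*$.

Every finite extension of $M_0(\alpha)$ has degree a power of $\ell$.
If $\ell = 2$, then for each $y \in K_0$ the cubic equation $x^3 = y^2 - \alpha^3$ has a root in $M_0(\alpha)$.
If $\ell = 3$, then for each $x \in K_0$ the quadratic equation $y^2 = x^3 + \alpha^2$ has a root in $M_0(\alpha)$.
Since $K_0$ is infinite, $E(M_0(\alpha))$ contains infinitely many points of degree at most $3$ over $k_0(\alpha)$.
By Lemma~\ref{basic}(\ref{torsion}), one of them has infinite order.
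We obtain (\ref{s-a}) and (\ref{s-P}) by enlarging $k_0$ inside $M_0$.
\end{proof}

Let $k$ be any field with $k_0 \subseteq k \subseteq M$.
In the end we will use both $k = k_0$ and $k = k_0 K$.
Put
\[
	k' = k(\alpha), \qquad \Lambda = k(B), \qquad \Lambda' = k'(C), \qquad \Omega = M(\alpha)\lau{s}.
\]
The field $\Lambda'$ has the basis $\alpha^i s^j$ $(0 \leq i, j < \ell)$ over $\Lambda$.
Expansion at $o$ gives inclusions $\Lambda' \subseteq k'\lau{s} \subseteq \Omega$ and $\Lambda \subseteq k\lau{s^\ell}$.
Let $v$ be the $s$-adic valuation on $\Omega$, so $v(t) = \delta$.
Since $E$ is defined over $k'$, setting $s = 0$ gives a homomorphism $\red \colon E(k'\lau{s}) \to E(k')$.

\begin{lem}\label{local}
Every element of $\Lambda$ is an $\ell$-th power in $\Omega$.
Every non-zero norm from $\Omega[W]/(W^\ell - \alpha)$ to $\Omega$ has valuation divisible by $\ell$.
\end{lem}

\begin{proof}
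A non-zero element of $\Lambda$ has the form $c s^{\ell n} u$ with $c \in M^*$, $n \in \Z$ and $v(u-1) > 0$.
The factor $u$ is an $\ell$-th power by Hensel's Lemma.
The factor $c$ is an $\ell$-th power in $M(\alpha)$, since $a = \alpha^\ell$ generates $M^*/M^{*\ell}$.

The norm of $\alpha$ from $M(\alpha)$ to $M$ is $\pm a$.
This is not an $\ell$-th power in $M$, because $-1$ is one and $a$ is not.
So $\alpha$ is not an $\ell$-th power in $M(\alpha)$.
Hence $\Omega[W]/(W^\ell - \alpha)$ is an unramified field extension of $\Omega$ of degree $\ell$.
\end{proof}

The twist also ensures that $E$ has only constant points over $\Lambda'$.

\begin{lem}\label{constants}
We have $E(\Lambda') = E(k')$.
\end{lem}

\begin{proof}
A point of $E(\Lambda')$ is a morphism $f \colon C \to E$ over $k'$.
With $\iota$ as in \eqref{eq-iota}, the morphism $g = \iota \circ (f - f(o))$ is defined over $k_0$
by Proposition~\ref{setup}(\ref{s-hom}).
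Since $\alpha$ is not an $\ell$-th power in $M(\alpha)$, some automorphism of $\overline{K}$ over $M(\alpha)$
sends $\beta$ to $\zeta \beta$ with $\zeta \in \mu_\ell \setminus \{1\}$.
Applying it to $g$, we find $g = [\zeta] \circ g$.
So the image of $g$ lies in the finite kernel of $1 - [\zeta]$, and $f$ is constant.
\end{proof}

\begin{defi}
A pair $(P_1, P_2) \in E(k')^2$ is \emph{admissible} if $2P_1 \neq 0$, $2P_2 \neq 0$ and $P_1 \neq \pm P_2$.
For such a pair, put $x_i = x(P_i)$ and
\begin{equation}\label{eq-L}
	L = \Lambda'[x,y] \big/ \big( (x - x_1)(x - x_2) - t, \ y^2 - x^3 - \alpha^{6/\ell} \big).
\end{equation}
This algebra has the basis $1, x, y, xy$ over $\Lambda'$.
We write $X$ for the point $(x,y) \in E(L)$.
\end{defi}

The first relation in \eqref{eq-L} puts all four points $\pm P_1, \pm P_2$ above the place $o$.

\begin{lem}\label{places}
Let $(P_1, P_2)$ be admissible.
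Then $L$ is a field, and for each $R \in \{\pm P_1, \pm P_2\}$
there is a $\Lambda'$-embedding $j_R \colon L \to k'\lau{s}$, such that the following hold.
\begin{compactenum}[(i)]
\item\label{p-val} We have $v\big(j_R(z(X - R))\big) = \delta$.
\item\label{p-trace} For every $\Phi \in E(L)$ there are $\psi \in \End(E)$ and $c \in E(k')$ such that
\[
	\delta \cdot \red(j_R \Phi) = \psi R + c \qquad \text{for all $R \in \{\pm P_1, \pm P_2\}$}.
\]
\end{compactenum}
\end{lem}

\begin{proof}
Embed $k'(t)$ in $k'(E)$ by sending $t$ to the function $(x - x_1)(x - x_2)$, which has degree $4$.
Then $L = \Lambda' \otimes_{k'(t)} k'(E)$, and $X$ is the generic point of $E$.
By admissibility, this function has a simple zero at $R$.
So the completion of $k'(E)$ at $R$ is $k'\lau{t}$.
By Proposition~\ref{setup}(\ref{s-t}), the extension $\Lambda'/k'(t)$ is separable of degree $\delta$,
and $o$ is its only place above $t = 0$.
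Therefore
\begin{equation}\label{eq-completion}
	L \otimes_{k'(E)} k'\lau{t} = \Lambda' \otimes_{k'(t)} k'\lau{t} = k'\lau{s}.
\end{equation}
This gives the embedding $j_R$.
In particular $L$ is a domain, hence a field, and it is separable of degree $\delta$ over $k'(E)$.
The function $z(X - R)$ is a uniformizer of $k'(E)$ at $R$.
Its valuation in $k'\lau{s}$ is therefore $v(t) = \delta$, which proves (\ref{p-val}).

Let $\Psi \in E(k'(E))$ be the sum of the $\delta$ conjugates of $\Phi$ over $k'(E)$.
It is a morphism from $E$ to $E$, so $\Psi = \psi X + c$ for some $\psi \in \End(E)$ and $c \in E(k')$.
Hence $\red(j_R \Psi) = \psi R + c$.
By \eqref{eq-completion}, $j_R \Psi$ is also the sum of the $\delta$ conjugates of $j_R \Phi$ over $k'\lau{t}$.
The extension $k'\lau{s}/k'\lau{t}$ is totally ramified, so these conjugates all have the same reduction.
This proves (\ref{p-trace}).
\end{proof}

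We can now write down the norm equations.

\begin{defi}\label{def-test}
Let $(P_1, P_2)$ be admissible and let $L$ be as in \eqref{eq-L}.
For $d = (d_1, d_2, d_3) \in (\Lambda^*)^3$, put
\[
	A_d = L[Y_1, Y_2, Y_3] \big/ (Y_1^\ell - d_1, \ Y_2^\ell - d_2, \ Y_3^\ell - d_3).
\]
An element of $L^*$ is a \emph{$d$-norm} if it is a norm from $A_d[W]/(W^\ell - \alpha)$ to $A_d$.

Let $\mathcal{C}(P_1, P_2)$ be the set of pairs $(Q_1, Q_2) \in E(k')^2$
for which there exist $\Phi \in E(L)$ and $d \in (\Lambda^*)^3$ such that,
for all $i \in \{1,2\}$ and $\eps \in \{1,-1\}$,
\begin{equation}\label{eq-test}
	\Phi - \eps Q_i \notin \Sigma
	\qquad \text{and} \qquad
	\frac{z(\Phi - \eps Q_i)}{z(X - \eps P_i)} \text{ is a $d$-norm}.
\end{equation}
\end{defi}

The $d_i$ may be non-constant, but they must lie in $\Lambda$ and not merely in $\Lambda'$.
Our main result on these equations is the following.

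\begin{st}\label{test}
Let $(P_1, P_2)$ be admissible.
\begin{compactenum}[(i)]
\item\label{t-yes} For every good prime $q$, we have $(qP_1, qP_2) \in \mathcal{C}(P_1, P_2)$.
\item\label{t-no} If $(Q_1, Q_2) \in \mathcal{C}(P_1, P_2)$,
then $12 \delta \cdot (Q_1, Q_2) = (\psi P_1, \psi P_2)$ for some $\psi \in \End(E)$.
\end{compactenum}
\end{st}

\begin{proof}
For (\ref{t-yes}), take $\Phi = qX$ and take the $d_i \in \kappa^* \subseteq \Lambda^*$ from Proposition~\ref{identity}.
Fix $i$ and $\eps$, and put $R = X - \eps P_i$.
This point is non-constant, so it has infinite order.
Hence $\Phi - \eps q P_i = qR$ is not in $\Sigma$, and the quotient in \eqref{eq-test} is $z(qR)/z(R)$.
The algebra $A_d$ is a finite product of fields, each containing $L$ and $\ell$-th roots of $d_1, d_2, d_3$.
Corollary~\ref{twisted}, applied in each factor, shows that the quotient is a $d$-norm.

For (\ref{t-no}), let $\Phi$ and $d$ satisfy \eqref{eq-test}.
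Fix $i$ and $\eps$, and write $j = j_{\eps P_i}$.
By Lemma~\ref{local}, the elements $d_1, d_2, d_3$ are $\ell$-th powers in $\Omega$.
So $j$ extends to a ring homomorphism $A_d \to \Omega$.
Norms are compatible with base change, hence $j$ sends every $d$-norm
to a norm from $\Omega[W]/(W^\ell - \alpha)$.
By Lemma~\ref{local} and Lemma~\ref{places}(\ref{p-val}), it follows that
\[
	v\big( z(j\Phi - \eps Q_i) \big) \equiv v\big( j(z(X - \eps P_i)) \big) = \delta \not\equiv 0 \pmod \ell.
\]
The function $z$ is regular and non-zero outside $\Sigma$.
Since this valuation is not zero, the point $j\Phi - \eps Q_i$ reduces to a point of $\Sigma \subseteq E[6]$.
Thus $6 \red(j\Phi) = 6 \eps Q_i$.

Now take $\psi$ and $c$ from Lemma~\ref{places}(\ref{p-trace}).
They do not depend on $i$ or $\eps$, and we obtain
\[
	6 \delta \eps Q_i = 6 \eps \psi P_i + 6c \qquad \text{for all $i$, $\eps$}.
\]
Subtracting the equation for $\eps = -1$ from the one for $\eps = 1$ gives
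$12 \delta Q_i = 12 \psi P_i$ for $i = 1, 2$.
So the endomorphism $12\psi$ has the required property.
\end{proof}

\section{Diophantine undecidability}\label{sec-undec}

We keep the notation of Section~\ref{sec-norm}.
A point of $E(\Lambda')$ is represented by the triple $(x,y,1)$ or $(0,1,0)$,
and elements of $\Lambda'$ by their coordinates in the basis $\alpha^i s^j$.
In this way, $E(\Lambda')$ becomes a subset of a power of $\Lambda$.
We call a set \emph{uniformly diophantine} if it is diophantine over $\Lambda$
and can be defined by a system with coefficients in $k_0(B)$ which is the same for all $k$.

\begin{prop}\label{C-dioph}
The set of quadruples $(P_1, P_2, Q_1, Q_2) \in E(k')^4$ with $(P_1, P_2)$ admissible
and $(Q_1, Q_2) \in \mathcal{C}(P_1, P_2)$ is uniformly diophantine.
\end{prop}

\begin{proof}
By Lemma~\ref{constants}, the set $E(k')$ is defined by the equation of $E$ over $\Lambda'$.
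Over any field, the group law of $E$ is given by finitely many cases,
each described by equations and inequations.
The same holds for admissibility and for the condition of lying outside $\Sigma$.
Inequations can be removed, because $\Lambda'$ and $L$ are fields.

The algebras $L$, $A_d$ and $A_d[W]/(W^\ell - \alpha)$ have monomial bases over $\Lambda'$ of fixed size.
Their structure constants are polynomials in $x_1$, $x_2$, $t$, $\alpha$ and the $d_i$,
and the norm is a polynomial map.
Restriction of scalars turns \eqref{eq-test} into a diophantine condition over $\Lambda$,
in which $d_1, d_2, d_3$ are unknowns ranging over $\Lambda^*$.
The coefficients come from $a$, $s^\ell$ and the coordinates of $t$, all of which lie in $k_0(B)$.
\end{proof}

Next we pass from prime multiples to arbitrary multiples.

\begin{prop}\label{D-dioph}
For admissible $\mathbf{P} = (P_1, P_2)$ there are sets $\mathcal{D}(\mathbf{P}) \subseteq E(k')^2$ with
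\[
	\Ok \cdot \mathbf{P} \subseteq \mathcal{D}(\mathbf{P}) \subseteq \End(E) \cdot \mathbf{P},
\]
such that the relation $\mathbf{Q} \in \mathcal{D}(\mathbf{P})$ is uniformly diophantine.
\end{prop}

\begin{proof}
Let $\mathcal{C}'$ be the set of all
$\mathbf{Q}_1 + \mathbf{Q}_2 + \mathbf{Q}_3 - \mathbf{Q}_4 - \mathbf{Q}_5 - \mathbf{Q}_6$
with $\mathbf{Q}_1, \dots, \mathbf{Q}_6 \in \mathcal{C}(\mathbf{P})$.
Theorem~\ref{test} and Corollary~\ref{sixprimes} give
\[
	m \Z \cdot \mathbf{P} \subseteq \mathcal{C}'
	\qquad \text{and} \qquad
	12 \delta \cdot \mathcal{C}' \subseteq \End(E) \cdot \mathbf{P}.
\]
Let $r$ run through a fixed system of representatives for the finite ring $\Ok / 12 \delta m \Ok$, and define
\[
	\mathcal{D}(\mathbf{P}) = \bigcup_r
	\big( r \mathbf{P} + 12 \delta \cdot \mathcal{C}' + 12 \delta \omega \cdot \mathcal{C}' \big).
\]
This set is contained in $\End(E) \cdot \mathbf{P}$.
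It contains $\Ok \cdot \mathbf{P}$, since every element of $\Ok$ can be written as
$r + 12 \delta m (n_1 + \omega n_2)$ with $n_1, n_2 \in \Z$.
The definition uses $\mathcal{C}(\mathbf{P})$, the group law and the automorphism $[\omega]$ a fixed number of times.
So the relation is uniformly diophantine by Proposition~\ref{C-dioph}.
\end{proof}

Recall the point $P \in E(k_0(\alpha))$ of infinite order from Proposition~\ref{setup}(\ref{s-P}).

\begin{st}\label{model}
The map $n \mapsto nP$ is a diophantine model of $\Ok$ in $\Lambda$,
and its restriction to $\Z$ is a diophantine model of $\Z$.
All the sets involved are uniformly diophantine.
\end{st}

\begin{proof}
The map is injective by Lemma~\ref{basic}(\ref{faithful}).
The pair $(P, \omega P)$ is admissible, and we claim that for $Q \in E(k')$
\[
	Q \in \Ok P \iff (Q, \omega Q) \in \mathcal{D}(P, \omega P).
\]
The implication from left to right is clear.
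Conversely, suppose that $Q = \psi P$ and $\omega Q = \psi \omega P$ with $\psi \in \End(E)$.
Then $\omega \psi P = \psi \omega P$.
By Lemma~\ref{basic}, $\psi$ commutes with $\omega$ and therefore lies in $\Ok$.
This proves the claim, so the image of $\Ok$ is uniformly diophantine.

Addition is given by the group law.
For multiplication, let $n_1, n_2, n_3 \in \Ok$.
If $n_1 \in \{0, 1, -1\}$, then the condition $n_3 = n_1 n_2$ says that
$n_3 P$ equals $0$, $n_2 P$ or $-n_2 P$ respectively.
Otherwise $(P, n_1 P)$ is admissible, and
\[
	n_3 = n_1 n_2 \iff (n_2 P, n_3 P) \in \mathcal{D}(P, n_1 P).
\]
Indeed, if $n_3 = n_1 n_2$, then $(n_2 P, n_3 P) = n_2 \cdot (P, n_1 P)$.
Conversely, if $n_2 P = \psi P$ and $n_3 P = \psi n_1 P$, then $\psi = n_2$ and $n_3 = n_2 n_1$
by Lemma~\ref{basic}(\ref{faithful}).

This gives the model of $\Ok$.
Translating the definition from Theorem~\ref{denef} into this model
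shows that $\Z P$ is uniformly diophantine as well.
\end{proof}

We are ready to prove the results of the introduction.

\begin{proof}[Proof of Theorem~\ref{main-coeff}]
The field $k_0 F_0 = k_0(B)$ is regular over $k_0$, and it has transcendence degree $1$
both over $k_0$ and after composition with $K$.
So it is linearly disjoint from $k_0 K$ over $k_0$.
For $k = k_0 K$ we therefore have $\Lambda = k_0 F$.
This is a finite extension of $F$, so Theorem~\ref{model} gives a diophantine model of $\Z$ in $F$.

Let $f$ be a polynomial over $\Z$ in any number of variables.
Using Theorem~\ref{model}, we can compute from $f$ a system $S_f$ of equations over $k_0 F_0$
such that, for every $k$, the system $S_f$ has a solution in $k(B)$ if and only if $f$ has an integer zero.
Let $A = F \otimes_{F_0} k_0 F_0$.
There are homomorphisms of $k_0 F_0$-algebras
\[
	k_0 F_0 \to A \to k_0 F.
\]
The outer terms are the fields $k(B)$ for $k = k_0$ and for $k = k_0 K$.
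Homomorphisms send solutions to solutions.
Hence $S_f$ has a solution in $A$ if and only if $f$ has an integer zero.

A basis of $k_0 F_0$ over $F_0$ is a basis of $A$ over $F$, with structure constants in $F_0$.
Restriction of scalars turns $S_f$, effectively, into a system with coefficients in $F_0$
which is solvable in $F$ if and only if $f$ has an integer zero.
By \cite{matiyasevich}, no algorithm decides this.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $F = K(u_1, \dots, u_n)$ with $u_1$ transcendental over $K$.
Let $g$ be an irreducible separable polynomial over $K(\sqrt{-1})$ of degree divisible by $2$ or $3$.
Choose an infinite finitely generated subfield $K_0$ of $K$, so large that
all $u_i$ are algebraic over $K_0(u_1)$ and $g$ has coefficients in $K_0(\sqrt{-1})$.
Then $g$ is irreducible over $\widetilde K_0$,
and Theorem~\ref{main-coeff} applies with $F_0 = K_0(u_1, \dots, u_n)$.
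\end{proof}

\begin{proof}[Proof of Corollary~\ref{examples}]
In case (a), the relative algebraic closure of $\Q$ in $K(\sqrt{-1})$ carries a non-trivial discrete valuation.
The square root of a uniformizer generates a quadratic extension of it.

In case (b), let $K'$ be a proper finite extension of $K$.
By Weissauer's theorem \cite[Theorem 13.9.1]{fried-jarden},
a proper finite separable extension of a Galois extension of a Hilbertian field is Hilbertian.
So $K'(\sqrt{-1})$ is Hilbertian.
It therefore has a quadratic extension, which has even degree over $K(\sqrt{-1})$.

In both cases Theorem~\ref{main} applies.
For a rational function field $K(t)$, Theorem~\ref{main-coeff} applies with $K_0 = \Q$ and $F_0 = \Q(t)$,
and we can clear denominators.

A Hilbertian field $K$ is not algebraic over a finite field,
and $K(\sqrt{-1})$ is again Hilbertian, so it has a quadratic extension.
This gives (c).
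Finally, a finitely generated extension of transcendence degree $n \geq 2$ of a field $K$
is a function field in one variable over the Hilbertian field $K(t_1, \dots, t_{n-1})$.
So (d) follows from (c).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ayoub}
Raymond Ayoub, \emph{On Rademacher's extension of the Goldbach--Vinogradoff theorem},
Trans.\ Amer.\ Math.\ Soc. \textbf{74} (1953), 482--491.

\bibitem{bdd}
Karim Johannes Becher, Nicolas Daans, and Philip Dittmann,
\emph{Uniform existential definitions of valuations in function fields in one variable},
arXiv:2311.06044.

\bibitem{daans}
Nicolas Daans, \emph{Existentially defining valuations in function fields over large fields},
arXiv:2512.04896, version of November 2026.

\bibitem{degroote-demeyer}
Claudia Degroote and Jeroen Demeyer,
\emph{Hilbert's Tenth Problem for rational function fields over p-adic fields},
J.\ Algebra \textbf{361} (2012), 172--187.

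\bibitem{demeyer-valued}
Jeroen Demeyer, \emph{Hilbert's Tenth Problem for function fields over valued fields in characteristic zero},
arXiv:0902.0247.

\bibitem{denef-quadratic}
Jan Denef, \emph{Hilbert's tenth problem for quadratic rings},
Proc.\ Amer.\ Math.\ Soc. \textbf{48} (1975), 214--220.

\bibitem{denef-real}
Jan Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions},
Trans.\ Amer.\ Math.\ Soc. \textbf{242} (1978), 391--399.

\bibitem{eisentraeger-complex}
Kirsten Eisentr\"ager, \emph{Hilbert's Tenth Problem for function fields of varieties over $\C$},
Int.\ Math.\ Res.\ Not. (2004), no.~59, 3191--3205.

\bibitem{eisentraeger-padic}
Kirsten Eisentr\"ager,
\emph{Hilbert's Tenth Problem for function fields of varieties over number fields and p-adic fields},
J.\ Algebra \textbf{310} (2007), 775--792.

\bibitem{eisentraeger-shlapentokh}
Kirsten Eisentr\"ager and Alexandra Shlapentokh,
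\emph{Hilbert's Tenth Problem over function fields of positive characteristic
not containing the algebraic closure of a finite field},
J.\ Eur.\ Math.\ Soc. \textbf{19} (2017), 2103--2138.

\bibitem{fehm-petersen}
Arno Fehm and Sebastian Petersen, \emph{On the rank of abelian varieties over ample fields},
Int.\ J.\ Number Theory \textbf{6} (2010), 579--586.

\bibitem{fried}
Michael Fried, \emph{Galois groups and complex multiplication},
Trans.\ Amer.\ Math.\ Soc. \textbf{235} (1978), 141--163.

\bibitem{fried-jarden}
Michael Fried and Moshe Jarden, \emph{Field arithmetic}, third ed., Springer, 2008.

\bibitem{gms}
Robert Guralnick, Peter M\"uller, and Jan Saxl,
\emph{The rational function analogue of a question of Schur and exceptionality of permutation representations},
Mem.\ Amer.\ Math.\ Soc. \textbf{162} (2003), no.~773.

\bibitem{kato}
Kazuya Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms},
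Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem{kim-roush-complex}
Ki~Hang Kim and Fred Roush, \emph{Diophantine undecidability of $\C(t_1,t_2)$},
J.\ Algebra \textbf{150} (1992), 35--44.

\bibitem{kim-roush-padic}
Ki~Hang Kim and Fred Roush, \emph{Diophantine unsolvability over $p$-adic function fields},
J.\ Algebra \textbf{176} (1995), 83--110.

\bibitem{koymans-pagano}
Peter Koymans and Carlo Pagano, \emph{Hilbert's tenth problem via additive combinatorics},
arXiv:2412.01768.

\bibitem{matiyasevich}
Yuri Matiyasevich, \emph{The Diophantineness of enumerable sets},
Dokl.\ Akad.\ Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem{moret-bailly}
Laurent Moret-Bailly,
\emph{Elliptic curves and Hilbert's tenth problem for algebraic function fields over real and $p$-adic fields},
J.\ Reine Angew.\ Math. \textbf{587} (2005), 77--143.

\bibitem{silverman}
Joseph Silverman, \emph{The arithmetic of elliptic curves},
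Graduate Texts in Mathematics, no.~106, Springer, 1986.

\end{thebibliography}

\end{document}
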